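\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathcal E}
\newcommand{\Sh}{\mathcal S}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,d}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\numberwithin{equation}{section}

\title[Photonic crystals of small contrast]
{On the absolute continuity conjecture for photonic crystals of small contrast}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that the Maxwell operator of a three-dimensional crystal of
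smooth, positively curved dielectric inclusions has purely absolutely
continuous spectrum, provided the contrast is below a threshold
independent of the frequency. No symmetry is assumed, and some
nonconvex interfaces are allowed. The main step is a weighted bound for
the Neumann--Poincar\'e operator that is uniform in the complex
quasimomentum. It combines restriction estimates for planar waves with
an exact formula for the gradient of Faddeev's Green function.
\end{abstract}
\maketitle

\section{Introduction and outline of the argument}

Let $\Gamma\subset\R^3$ be a lattice and put $\T=\R^3/\Gamma$. An
\emph{interface} is a periodic surface $\Sigma\subset\R^3$, with a
periodic unit normal $\nu$, whose image in $\T$ is a closed embedded
$C^\infty$ surface. It may be disconnected. A photonic crystal is
described by a periodic permittivity $\eps>0$ that is locally constant
off $\Sigma$. Its Maxwell operator
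\[
M=\curl\eps^{-1}\curl
\]
acts on the divergence free fields in $L^2(\R^3;\C^3)$, and is defined
by the form $\int\eps^{-1}|\curl H|^2$. The following is the photonic
case of the absolute continuity conjecture for periodic operators. See
Kuchment's surveys \cite{K1,K2} for its history.

\begin{conjecture}\label{conj}
The spectrum of $M$ is purely absolutely continuous. Equivalently, none
of its band functions is constant.
\end{conjecture}

Thomas \cite{Th} proved the analogous statement for $-\Delta+V$. He gave
the quasimomentum an imaginary part of size $\tau$ and showed that the
free resolvent then tends to zero as $\tau\to\infty$. Morame \cite{Mo}
treated the Maxwell operator with smooth scalar coefficients. There are
versions for layers \cite{Su}, cylinders \cite{FP} and partially periodic
media \cite{FK}. These proofs reduce the problem to Schr\"odinger
operators whose potentials contain two derivatives of $\eps$, so they
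do not apply when $\eps$ jumps.

For scalar operators, more is known. Friedlander \cite{Fr} allows
variable leading coefficients in the presence of a mirror symmetry, and
Suslina--Shterenberg \cite{SS} allow potentials carried by surfaces.
Filonov \cite{Fi} showed that eigenvalues can occur for H\"older
continuous matrix coefficients. The preprint \cite{Gen} excludes flat
bands for generic coefficients, by deforming them analytically to
constants. Such an argument leaves an unspecified exceptional set, which
could accumulate at the homogeneous medium.

\subsection{The results}
Write $\eps_+$ for the value of $\eps$ on the side of $\Sigma$ into which
$\nu$ points, and $\eps_-$ for the other value. The \emph{contrast} is
\[
\delta=\max_\Sigma\frac{|\eps_+-\eps_-|}{\eps_++\eps_-}.
\]
We say that $\Sigma$ has a \emph{curved outline} if there is a unit
vector $e$ such that
\begin{equation}\label{eq:outline}
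\det\mathrm{II}\ne0\quad\text{and}\quad\mathrm{II}(e,e)\ne0
\qquad\text{at every point where }\nu\cdot e=0.
\end{equation}
Here $\mathrm{II}$ is the second fundamental form. For a periodic array
of disjoint bodies with positive Gaussian curvature, every $e$ works,
whatever their shapes, positions and orientations. Other examples are
arrays of round rings with parallel axes, and arrays of parallel pores
of revolution whose radius is a periodic Morse function of the height.
For these we take $e$ along the axes.

\begin{theorem}\label{thm:main}
Suppose $\Sigma$ has a curved outline. There is
$\delta_0=\delta_0(\Sigma,\Gamma)>0$ such that, whenever
$\delta<\delta_0$, the following operators have purely absolutely
continuous spectrum:
\begin{enumerate}
\item the Maxwell operator $M$;
\item the acoustic operator $w^{-1}(-\dv\eps\nabla+V)$ on
$L^2(\R^3,w\dd x)$, for all real periodic $V,w\in L^\infty$ with
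$\operatorname{ess\,inf}w>0$.
\end{enumerate}
\end{theorem}

The theorem covers the whole spectrum. This is beyond the reach of
perturbation theory at real quasimomentum: near the energy $\lambda$ the
perturbation has size $\delta\lambda$, while the mean spacing of the
bands is of order $\lambda^{-1/2}$.

We now state the underlying estimate. By compactness,
\eqref{eq:outline} is an open condition on $e$. We may thus assume that
$e=\gamma/|\gamma|$ with $\gamma\in\Gamma$. Choose coordinates
$x=(x_1,x')\in\R\times\R^2$ with $e=(1,0,0)$, and fix $k\in\R^3$ with
$k\cdot\gamma=\pi$. Call $u$ \emph{$k$-periodic} if
$u(x+m)=e^{ik\cdot m}u(x)$ for $m\in\Gamma$. Norms of such functions
are taken over one period. Their frequencies lie in
\[
\Lambda=\{\xi\in\R^3:(\xi-k)\cdot\Gamma\subset2\pi\Z\},
\]
and $|\xi_1|\ge\pi/|\gamma|$ on $\Lambda$. Put
$\nabla_\tau=\nabla-\tau e$. The symbol of
$P_\tau=-\nabla_\tau\cdot\nabla_\tau$ is
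\[
p(\xi)=|\xi|^2-\tau^2+2i\tau\xi_1
=(|\xi'|-\tau+i\xi_1)(|\xi'|+\tau-i\xi_1).
\]
If $d_\xi$ is the distance from $\xi$ to the circle
$\{\xi_1=0,\ |\xi'|=\tau\}$, then
\begin{equation}\label{eq:p}
|p(\xi)|\asymp d_\xi(\tau+|\xi|),\qquad
d_\xi\ge\pi/|\gamma|\quad\text{on }\Lambda.
\end{equation}
Hence $P_\tau$ has an inverse $G_\tau$ on $k$-periodic distributions.

Let $dA$ be area measure on $\Sigma$. For a $k$-periodic
$\phi\in H^{1/2}(\Sigma)$, the single layer potential $G_\tau(\phi\dd A)$
is of class $H^2$ on each side of $\Sigma$. Define $K_\tau\phi$ to be
the mean of the two traces of $\nu\cdot\nabla_\tau G_\tau(\phi\dd A)$,
and set
\[
\|\phi\|_*=\bigl\||\nu_1|^{-1/8}\phi\bigr\|_{L^2(\Sigma)}.
\]

\begin{theorem}\label{thm:K}
Under \eqref{eq:outline} there are $C_*$ and $\tau_0$ such that, for
$\tau\ge\tau_0$,
\begin{gather}
\|K_\tau\phi\|_*\le C_*\|\phi\|_*,\label{eq:K}\\
\|\nabla_\tau G_\tau(\phi\dd A)\|_2+\tau\|G_\tau(\phi\dd A)\|_2
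\lesssim(\log\tau)^{1/2}\|\phi\|_*.\label{eq:volume}
\end{gather}
\end{theorem}

We will obtain Theorem~\ref{thm:main} with $\delta_0=1/(2C_*)$.
Implicit constants may depend on $\Sigma$, $\Gamma$ and $\gamma$, but
never on $\tau$.

\subsection{Plan of the proof}
The difficulties come from the \emph{shadow curve} and the strips
around it,
\[
\Sh=\{x\in\Sigma:\nu_1(x)=0\},\qquad
\Sigma_\sigma=\{x\in\Sigma:\sigma/2<|\nu_1(x)|\le\sigma\},
\]
where $\sigma\le1$ is dyadic. Waves with frequencies near the zeros of
$p$ travel orthogonally to $e$, and they can graze $\Sigma$ only along
$\Sh$.

\smallskip
\emph{Restriction to strips.} Section~\ref{sec:restriction} estimates
planar Helmholtz waves on $\Sigma_\sigma$. We slice the strip into
curves and sort the directions into bands, according to their normal
component. The normal derivative satisfies a better estimate than the
wave itself.

\emph{The kernel.} Section~\ref{sec:kernel} writes the gradient of the
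free Green function as a radial vector field plus a multiple of $e$.
That multiple is half the kernel of the planar disc multiplier.

\emph{Three ranges of distance.} Section~\ref{sec:bound} proves
Theorem~\ref{thm:K}. At a point of $\Sigma_\sigma$, all distances
smaller than $\sigma$ are handled by the exact formula and Plancherel's
theorem. A distance $\rho\gtrsim\sigma$ contributes
$O((\sigma/\rho)^{1/2})$, which Schur's test can sum. The lattice enters
through a smooth remainder.

\emph{Complex quasimomenta.} In Section~\ref{sec:spectrum}, a flat band
produces a surface charge $\phi$ with
$\|\phi\|_*\le(2\delta C_*+o(1))\|\phi\|_*$. The charge must vanish,
and the Bloch wave vanishes with it.

\begin{remark}[What remains open]
We do not prove Conjecture~\ref{conj} in full. Large contrast would
require information on the spectrum of $K_\tau$, not just on its norm,
and we have not computed $\delta_0$. Condition \eqref{eq:outline}
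excludes cusps and inflection points in the projection of $\Sh$. Near
such points our summation over distances breaks down.
\end{remark}

\subsection{A flat interface}
The plane $\{x_1=0\}$ in $\R^3$ shows what to expect. By
Lemma~\ref{lem:formula} below, the analogue of $K_\tau$ is then the
Fourier multiplier $\frac12\mathbf1_{|\xi'|<\tau}$. Its norm is $1/2$ for
every $\tau$. Thus a jump in $\eps$, unlike a bounded potential, does
not become negligible as $\tau\to\infty$. Moreover, cutting the kernel
at dyadic distances between $1/\tau$ and $1$ and adding the norms costs
$\log\tau$. Since $\tau$ has to grow with the energy, even this loss
would limit the conclusion to a bounded part of the spectrum.

\subsection{Related techniques}
The reduction of a transmission problem to the Neumann--Poincar\'e
operator is classical; see for example \cite{EFV}. The Green function of
$P_\tau$ on $\R^3$ is due to Faddeev \cite{Fa}. Haberman--Tataru
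\cite{HT} decompose it according to the distance to the zeros of $p$.
In the plane, Pombo \cite{Po} studies Faddeev solutions for
conductivities with jumps.

Decompositions by the normal component of the frequency appear in the
restriction estimates of Tacy \cite{Ta} and Galkowski \cite{Ga}.
Demeter \cite{De} combines them with slicing and a block Schur test to
get a loss-free bound for toral eigenfunctions. We use the same
combination, with an elementary estimate on the slices. For layer
potentials at large real frequency, see Han--Tacy \cite{HaT}.

\section{Restriction of planar waves to the interface}\label{sec:restriction}

This section begins with a trace inequality on curves that are
transversal to the directions of propagation. Integration over slices
transfers it to the strips, and a decomposition into bands removes the
transversality assumption. Throughout, $R>0$ is arbitrary and
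\[
\E_Rf(x)=\int_{S^1}e^{iR\omega\cdot x'}f(\omega)\dd\omega.
\]
We identify $\omega\in S^1$ with $(0,\omega)\in\R^3$.

\subsection{Traces on Lipschitz graphs}

\begin{lemma}\label{lem:graph}
Write $x'=(s,n)$ and $\omega=(\cos\theta,\sin\theta)$. Let $b>0$, and
let $F$ be a Lipschitz function on a bounded interval $I$ with
$|F'|\le b$. If $f$ is supported where $|\sin\theta|\ge4b$, then
\[
\int_I|\E_Rf(s,F(s))|^2\dd s
\le\frac CR\int\frac{|f|^2}{|\sin\theta|}\dd\theta,
\]
with an absolute constant $C$.
\end{lemma}

\begin{proof}
By splitting $f$ and reflecting, we may assume $0<\theta\le\pi/2$ on its
support. Let $\|f\|_\circ^2=\int|f|^2/\sin\theta$. Extend $F$ to a
compactly supported function on $\R$ with $|F'|\le b$, and put
\[
Tf(s)=\E_Rf(s,F(s)),\qquad T_0f(s)=\E_Rf(s,0).
\]
Plancherel's theorem in the variable $R\cos\theta$ gives
$\|T_0f\|_2^2=2\pi R^{-1}\|f\|_\circ^2$. The kernel of $T-T_0$ is bounded
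and compactly supported. So the best constant $N$ in
$\|Tf\|_2\le N\|f\|_\circ$, over $f$ with the given support, is finite.

Set $\alpha=R(\cos\theta-\cos\theta')$ and
$\beta=R(\sin\theta-\sin\theta')$. The quadratic form
$\|Tf\|_2^2-\|T_0f\|_2^2$ has kernel
\[
\int e^{i\alpha s}(e^{i\beta F(s)}-1)\dd s
=-\frac\beta\alpha\int F'(s)e^{i\alpha s+i\beta F(s)}\dd s.
\]
With $q=\tan(\theta/2)$ and $q'=\tan(\theta'/2)$, both in $[2b,1]$,
\[
-\frac\beta\alpha=\cot\frac{\theta+\theta'}2=\frac{1-qq'}{q+q'}
=\int_0^\infty(1-qq')e^{-vq}e^{-vq'}\dd v.
\]
Therefore
\[
\begin{aligned}
\|Tf\|_2^2-\|T_0f\|_2^2
&=\int_0^\infty\!\!\int F'\bigl(|T(e^{-vq}f)|^2-|T(qe^{-vq}f)|^2\bigr)
\dd s\dd v\\
&\le2bN^2\|f\|_\circ^2\int_0^\infty e^{-4bv}\dd v
=\tfrac12N^2\|f\|_\circ^2.
\end{aligned}
\]
It follows that $N^2\le4\pi/R$.
\end{proof}

Split $f$ according to whether $|\sin\theta|\ge2^{-1/2}$, and integrate
the identity for $T_0$ over lines parallel to the corresponding axis.
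This gives the Agmon--H\"ormander inequality \cite{AH}
\begin{equation}\label{eq:AH}
\int_{|x'-z'|\le r}|\E_Rf|^2\dd x'\lesssim\frac rR\|f\|_2^2.
\end{equation}

\subsection{Two estimates on a strip}
On $\Sh$ the vector $e$ is tangent to $\Sigma$, and
$d\nu_1(e)=\pm\mathrm{II}(e,e)\ne0$. Thus $\Sh$ is a smooth curve,
possibly empty, and for small $\sigma$ the strip $\Sigma_\sigma$ lies
within $O(\sigma)$ of it. Also $|\nu_1|^{-1/8}\in L^6(\Sigma)$, so
\begin{equation}\label{eq:L3}
\|\phi\|_{L^2(\Sigma)}\le\|\phi\|_*\lesssim\|\phi\|_{L^3(\Sigma)}.
\end{equation}
Since $\det\mathrm{II}\ne0$ on $\Sh$, the map $\nu:\Sh\to S^1$ is an
immersion.

\begin{lemma}[Transversal directions]\label{lem:trans}
There are $\rho_0,C_0>0$ with the following property. If $z\in\Sh$,
$\rho\le\rho_0$, and $f$ is supported where
$|\nu(z)\cdot\omega|\ge C_0\rho$, then
\[
\int_{\Sigma_\sigma\cap B(z,\rho)}|\E_Rf|^2\dd A
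\lesssim\frac\sigma R\int\frac{|f(\omega)|^2}{|\nu(z)\cdot\omega|}\dd\omega.
\]
\end{lemma}

\begin{proof}
Take the $n$ axis along $\nu(z)$, so that
$\nu(z)\cdot\omega=\sin\theta$. Because $d\nu_1(e)\ne0=ds(e)$, the
functions $(s,\nu_1)$ are coordinates on $\Sigma$ near $z$, uniformly in
$z$, and $dA\asymp ds\dd\nu_1$. Enclose $\Sigma\cap B(z,\rho)$ in a
coordinate square of side $O(\rho)$. In this square the slice
$\{\nu_1=c\}$ is a curve $(t_c(s),s,F_c(s))$ with $t_c'=O(1)$. Its
tangent is orthogonal to $\nu=\nu(z)+O(\rho)$, whence $F_c'=O(\rho)$.
Apply Lemma~\ref{lem:graph} to each $F_c$ and integrate over
$|c|\le\sigma$.
\end{proof}

For the second estimate, recall that
\begin{equation}\label{eq:kappa}
\kappa(x,y):=\frac{\nu(x)\cdot(x-y)}{|x-y|^2}=O(1)
\qquad(x,y\in\Sigma,\ x\ne y).
\end{equation}
In particular, $x'=y'$ forces $|x-y|\gtrsim|\nu_1(x)|$. We can therefore
fix a small dyadic $\rho_1$ such that, for every $z\in\Sigma_\sigma$,
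\begin{equation}\label{eq:whitney}
x\mapsto x'\text{ is injective and }\ \sigma/4\le|\nu_1|\le2\sigma
\quad\text{on }\Sigma\cap B(z,2\rho_1\sigma).
\end{equation}
We also require that balls of radius $4\rho_1$ embed in $\T$ and meet
$\Sigma$ inside coordinate patches. The Jacobian of $x\mapsto x'$ is
$|\nu_1|$. Hence \eqref{eq:AH} gives, for every ball $B$ of radius
$O(\sigma)$ and every $f$,
\begin{equation}\label{eq:small}
\int_{\Sigma_\sigma\cap B}|\E_Rf|^2\dd A\lesssim R^{-1}\|f\|_2^2.
\end{equation}

\subsection{Adding up the normal bands}

\begin{proposition}[Restriction to a strip]\label{prop:strip}
Fix $L\ge1$. Let $0<\rho\le1$, and let $z\in\Sigma$ satisfy
$|\nu_1(z)|\le L\rho$. Put $U=\Sigma_\sigma\cap B(z,\rho)$ and
$a(\omega)=|\nu(z)\cdot\omega|+\rho$. Then
\begin{align}
\|\E_Rf\|_{L^2(U)}^2
&\lesssim_L\frac\rho R\int|f|^2a^{-1}\dd\omega,\label{eq:source}\\
\|\nu\cdot\E_R(\omega f)\|_{L^2(U)}^2+\|\nu_1\E_Rf\|_{L^2(U)}^2
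&\lesssim_L\frac\sigma R\int|f|^2a\dd\omega.\label{eq:target}
\end{align}
\end{proposition}

\begin{proof}
We may assume $\sigma\lesssim\rho$, since otherwise $U$ is empty. Then
$\sigma\rho\lesssim a^2$, so the bound for $\nu_1\E_Rf$ follows from
\eqref{eq:source}. Let $\sigma_0$ be a small constant. If
$\sigma>\sigma_0$, then $\rho\asymp a\asymp1$, and both estimates follow
from \eqref{eq:small}. Assume now that $\sigma\le\sigma_0$.

\smallskip
\noindent\emph{Arcs and bands.}
For an arc $I\subset\Sh$ with $\sigma\le|I|\le\sigma_0$, let $z_I$ be its
midpoint. Let $U_I$ consist of the points of $\Sigma_\sigma$ whose
nearest point on $\Sh$ lies in $I$. Then $U_I\subset B(z_I,C_1|I|)$,
with $C_1$ independent of $\sigma_0$, and we take $C_1\sigma_0\le\rho_0$.
The set $U$ is covered by $O(1)$ sets $U_{I_0}$ with
\[
|I_0|=\max(\sigma,\sigma_0\rho)\asymp\rho,\qquad|z_{I_0}-z|\lesssim\rho.
\]
It suffices to treat one of them. Bisect $I_0$ repeatedly until the
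length lies in $[\sigma,2\sigma)$. Call the last arcs terminal, and
write $\widehat I$ for the parent of $I$. Define
\[
\Theta_I=\{\omega:|\nu(z_I)\cdot\omega|<C_2|I|\},
\]
where $C_2\ge C_0C_1$ is so large that
$\Theta_I\subset\Theta_{\widehat I}$. As $\nu|_\Sh$ is an immersion, the
sets $\Theta_I$ of any one generation have bounded overlap. Put
\[
f_0=f\mathbf1_{\Theta_{I_0}},\qquad
f_I=f\mathbf1_{\Theta_{\widehat I}\setminus\Theta_I}\quad(I\ne I_0).
\]
On $U_J$, with $J$ terminal, we use the decomposition
\begin{equation}\label{eq:bands}
f=(f-f_0)+\sum_{J\subset I\subsetneq I_0}f_I+f\mathbf1_{\Theta_J}.
\end{equation}
Note that $a\asymp\rho$ on $\Theta_{I_0}$, while
$a\asymp|\nu(z_{I_0})\cdot\omega|$ on its complement.

\smallskip
\noindent\emph{The wave.}
Lemma~\ref{lem:trans}, estimate \eqref{eq:small} and bounded overlap give
\begin{equation}\label{eq:three}
\begin{aligned}
\|\E_R(f-f_0)\|_{L^2(U_{I_0})}^2
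&\lesssim\frac\sigma R\int|f-f_0|^2a^{-1},\\
\sum_{|I|=\ell}\|\E_Rf_I\|_{L^2(U_I)}^2
&\lesssim\frac\sigma{R\ell}\|f_0\|_2^2,\\
\sum_{J\text{ terminal}}\|\E_R(f\mathbf1_{\Theta_J})\|_{L^2(U_J)}^2
&\lesssim\frac1R\|f_0\|_2^2.
\end{aligned}
\end{equation}
The numbers $(\sigma/\ell)^{1/2}$ have bounded sum over the generations.
The triangle inequality in \eqref{eq:bands} thus proves
\eqref{eq:source}.

\smallskip
\noindent\emph{Its normal derivative.}
For any $h$ and $x\in U_I$,
\[
\nu(x)\cdot\E_R(\omega h)
=\E_R\bigl((\nu(z_I)\cdot\omega)h\bigr)
+\bigl(\nu(x)-\nu(z_I)\bigr)\cdot\E_R(\omega h),
\]
and $|\nu(x)-\nu(z_I)|\lesssim|I|$. Apply this to each term of
\eqref{eq:bands}, using the arc attached to that term. The three right
sides in \eqref{eq:three} are replaced by
\[
\frac\sigma R\int|f-f_0|^2a,\qquad
\frac{\sigma\ell}R\|f_0\|_2^2,\qquad
\frac{\sigma^2}R\|f_0\|_2^2.
\]
This time the largest generation $\ell\asymp\rho$ dominates, and we
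obtain \eqref{eq:target}.
\end{proof}

\section{The Faddeev kernel}\label{sec:kernel}

We need two descriptions of the fundamental solution of $P_\tau$ on
$\R^3$. One is in physical space and exhibits the cancellation between
scales. The other is on the Fourier side and is suited to
Proposition~\ref{prop:strip}.

\subsection{An exact formula for the gradient}
Write $t=x_1$ and $r=|x'|$. With $J_0,J_1$ the Bessel functions, define
\[
g(x)=\frac{e^{\tau t}}{4\pi}
\left(\frac1{|x|}-\int_0^\tau e^{-vt}J_0(vr)\dd v\right),\qquad
D(x')=\frac{\tau J_1(\tau r)}{2\pi r}.
\]
Convolution with $D$ on $\R^2$ is the multiplier
$\mathbf1_{|\xi'|<\tau}$, so it has norm one on $L^2$. We use the
convention $\widehat u(\xi)=\int u(x)e^{-ix\cdot\xi}\dd x$.

\begin{lemma}\label{lem:formula}
We have $|g(x)|\lesssim|x|^{-1}$, $\widehat g=1/p$, and, for $x\ne0$,
\begin{equation}\label{eq:formula}
\nabla_\tau g(x)=\frac12D(x')\,e-\frac{x}{|x|^2}
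\left(\frac t2D(x')+\frac\tau{4\pi}J_0(\tau r)+g(x)\right).
\end{equation}
\end{lemma}

\begin{proof}
The classical identity $|x|^{-1}=\int_0^\infty e^{-v|t|}J_0(vr)\dd v$
gives
\[
4\pi g=
\begin{cases}
\int_\tau^\infty e^{-(v-\tau)t}J_0(vr)\dd v,&t>0,\\[2pt]
e^{-\tau|t|}|x|^{-1}-\int_0^\tau e^{-(\tau-v)|t|}J_0(vr)\dd v,&t<0.
\end{cases}
\]
Both integrals are at most $1/|t|$ in absolute value. They are also
$O(1/r)$, by the second mean value theorem, since $J_0$ has a bounded
primitive. This proves the first claim.

The Fourier transform of $g$ in $x'$, at $|\xi'|=v$, is
\[
\frac{e^{\tau t}}{2v}\bigl(e^{-v|t|}-\mathbf1_{v<\tau}e^{-vt}\bigr).
\]
For $v\ne\tau$ this is integrable in $t$, with transform
\[
\frac1{2v}\left(\frac1{v-\tau+i\xi_1}+\frac1{v+\tau-i\xi_1}\right)
=\frac1{p(\xi)}.
\]

Finally, the operators $t\partial_t+r\partial_r+1$ and
$t\partial_r-r\partial_t$ annihilate $|x|^{-1}$. They send
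$e^{-vt}J_0(vr)$ to
\[
\partial_v\bigl(ve^{-vt}J_0(vr)\bigr)\quad\text{and}\quad
\partial_v\bigl(ve^{-vt}J_1(vr)\bigr),
\]
respectively. Let $X_t,X_r$ be the axial and radial components of
$\nabla_\tau g=e^{\tau t}\nabla(e^{-\tau t}g)$. Integration in $v$ yields
\[
tX_t+rX_r=-g-\frac\tau{4\pi}J_0(\tau r),\qquad
tX_r-rX_t=-\frac r2D(x').
\]
The solution of this linear system is \eqref{eq:formula}.
\end{proof}

\subsection{The dyadic pieces}
Choose a radial $\chi\in C_c^\infty(B(0,1))$ with $\chi=1$ on
$B(0,1/2)$. For dyadic $\rho$ put
\[
\chi_\rho(x)=\chi(x/\rho),\qquad\beta_\rho=\chi_\rho-\chi_{\rho/2},\qquad
g_\rho=\beta_\rho g,
\]
and let $m=p^{-1}-\widehat{\chi_{\rho_1}g}$. We assume from here on
that $\tau\ge\tau_0:=1/\rho_1$.

\begin{lemma}\label{lem:multiplier}
For every $N$,
\begin{align}
|\widehat{g_\rho}(\xi)|&\lesssim_N\frac\rho\tau(1+\rho d_\xi)^{-N}
&&(\xi\in\R^3,\ \rho\ge1/\tau),\label{eq:grho}\\
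|m(\xi)|&\lesssim_N\tau^{-1}(1+d_\xi)^{-N}&&(\xi\in\Lambda).\label{eq:m}
\end{align}
\end{lemma}

\begin{proof}
We have $\widehat{g_\rho}=(2\pi)^{-3}\widehat{\beta_\rho}*p^{-1}$. By
\eqref{eq:p}, $|p|^{-1}\lesssim(\tau d_\xi)^{-1}$. Its mean over any ball
of radius $1/\rho\le\tau$ is therefore $O(\rho/\tau)$. This proves
\eqref{eq:grho} when $\rho d_\xi\le1$.

If $\rho d_\xi>1$, split $p^{-1}$ with a smooth cutoff that is supported
in $B(\xi,d_\xi/2)$ and equals one on $B(\xi,d_\xi/4)$. The outer part
contributes $O(\rho\tau^{-1}(\rho d_\xi)^{-N})$, by the bound on means and
the decay of $\widehat{\beta_\rho}$. On the larger ball,
$|\nabla p|\lesssim|p|/d_\xi$ and $|\nabla^2p|\lesssim|p|/d_\xi^2$. So the
derivatives of order $N$ of the inner part are
$O(\tau^{-1}d_\xi^{-1-N})$. All moments of $\widehat{\beta_\rho}$ vanish,
and Taylor's formula bounds the inner contribution by
$O(\tau^{-1}d_\xi^{-1}(\rho d_\xi)^{-N})$.

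The same splitting proves \eqref{eq:m}. Indeed, $d_\xi\gtrsim1$ on
$\Lambda$, and $(2\pi)^{-3}\widehat{\chi_{\rho_1}}$ has integral one and
vanishing higher moments.
\end{proof}

\section{The uniform boundary estimate}\label{sec:bound}

Here we prove Theorem~\ref{thm:K}. The kernel is cut at a distance that
depends on the strip containing the point of evaluation. Each resulting
operator is bounded separately in the norm $\|\cdot\|_*$.

\subsection{The decomposition}
On $k$-periodic distributions, $G_\tau$ is convolution with
$\chi_{\rho_1}g$ plus the smoothing multiplier $m$. Moreover,
$e^{-\tau x_1}g$ differs from the Newtonian kernel by a smooth function.
The jump relations for the single layer potential
\cite[Chapters~6 and~7]{Mc} therefore give
\[
K_\tau\phi(x)=\int_\Sigma\nu(x)\cdot\nabla_\tau(\chi_{\rho_1}g)(x-y)\,
\phi(y)\dd A(y)+K^{\mathrm{lat}}\phi(x),
\]
where $K^{\mathrm{lat}}$ is the contribution of $m$.

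Let $r_\sigma$ be the smallest dyadic number that is at least
$\max(\rho_1\sigma,1/\tau)$. For $x\in\Sigma_\sigma$, the kernel in the
integral equals
\begin{equation}\label{eq:split}
\chi_{r_\sigma}\,\nu(x)\cdot\nabla_\tau g
+g\,\nu(x)\cdot\nabla\chi_{r_\sigma}
+\sum_{r_\sigma<\rho\le\rho_1}\nu(x)\cdot\nabla_\tau g_\rho,
\end{equation}
with $g$, $g_\rho$ and the cutoffs evaluated at $x-y$.

A kernel of size $O(|x-y|^{-1})$, supported in $|x-y|\le\rho_1$, maps
$L^2(\Sigma)$ to $L^3(\Sigma)$ by Young's inequality. By \eqref{eq:L3} it
is bounded in $\|\cdot\|_*$, so such kernels may be discarded. The second
term in \eqref{eq:split} is of this type. Indeed, $\chi$ is radial, and
\eqref{eq:kappa} gives $\nu(x)\cdot\nabla\chi_{r_\sigma}(x-y)=O(1)$.

\subsection{Short distances}
By \eqref{eq:formula}, the first term in \eqref{eq:split} is
$\chi_{r_\sigma}(x-y)$ times
\begin{equation}\label{eq:short}
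\frac{\nu_1(x)}2D(x'-y')-\kappa(x,y)
\left(\frac{x_1-y_1}2D(x'-y')+\frac\tau{4\pi}J_0(\tau|x'-y'|)\right),
\end{equation}
up to the kernel $\chi_{r_\sigma}\kappa g=O(|x-y|^{-1})$. If
$\rho_1\sigma<1/\tau$, then $|x-y|\le2/\tau$ on the support. Since
$|D|\lesssim\tau^2$, the expression \eqref{eq:short} is then
$O(\tau)=O(|x-y|^{-1})$. We are left with the strips for which
$r_\sigma=\rho_1\sigma$.

Fix such a strip and a dyadic $\rho\le r_\sigma$. Cover the strip by
balls $B(z_j,\rho)$ with $\rho$-separated centers
$z_j\in\Sigma_\sigma$. The sets $Q_j=\Sigma\cap B(z_j,2\rho)$ have
bounded overlap. To estimate a kernel supported in $x\in\Sigma_\sigma$,
$|x-y|\le\rho$, it is thus enough to estimate it on each $L^2(Q_j)$. We
use two facts for this purpose.

First, by \eqref{eq:whitney}, a kernel depending only on $x',y'$ whose
norm on $L^2$ of the projection of $Q_j$ is $N$ has norm $O(N/\sigma)$ on
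$L^2(Q_j)$. For $D$ we have $N\le1$. For $\tau J_0(\tau|x'-y'|)$, which is
the kernel of $(2\pi)^{-1}\tau\E_\tau\E_\tau^*$, inequality \eqref{eq:AH}
gives $N\lesssim\rho$.

Second, suppose that a function of $(x,y)$ has derivatives of each order
$l\ge0$ of size $O(\rho^{-l})$, in local coordinates on
$\Sigma\times\Sigma$. Multiplying a kernel by it increases the norm on
$L^2(Q_j)$ by at most a constant factor. To see this, cut the function
off at scale $\rho$ and expand it in an absolutely convergent Fourier
series. This applies to
\[
\chi_\rho(x-y),\qquad\kappa(x,y)\beta_\rho(x-y),\qquad
\frac{x_1-y_1}\rho\,\kappa(x,y)\beta_\rho(x-y),
\]
because $\nu(x)\cdot(x-y)$ is smooth and vanishes to second order on the
diagonal.

Apply these facts to the first term of \eqref{eq:short} with
$\rho=r_\sigma$, without any further decomposition. The factor
$|\nu_1|\le\sigma$ compensates for the Jacobian, and the norm is $O(1)$.
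In the second term write
$\chi_{r_\sigma}=\sum_{\rho\le r_\sigma}\beta_\rho$. The piece at scale
$\rho$ has norm $O(\rho/\sigma)$, and the sum is again $O(1)$.

By \eqref{eq:whitney}, these operators connect $\Sigma_\sigma$ only to
strips $\Sigma_{\sigma'}$ with $\sigma'\asymp\sigma$. The weight
$|\nu_1|^{-1/8}$ is comparable on such strips. Hence the sum over
$\sigma$ is bounded in $\|\cdot\|_*$.

\subsection{Intermediate distances and Schur's test}
Let $K^\rho_{\sigma\sigma'}:L^2(\Sigma_{\sigma'})\to L^2(\Sigma_\sigma)$
have kernel $\nu(x)\cdot\nabla_\tau g_\rho(x-y)$, where
$r_\sigma<\rho\le\rho_1$. Then $\sigma<\rho/\rho_1$, and the operator
vanishes unless also $\sigma'\lesssim\rho$.

\begin{proposition}\label{prop:block}
$\|K^\rho_{\sigma\sigma'}\|\lesssim(\sigma/\rho)^{1/2}$.
\end{proposition}

\begin{proof}
As before, we may restrict $x$ and $y$ to a ball $B(z,2\rho)$ with
$z\in\Sigma_\sigma$. Proposition~\ref{prop:strip} applies to this ball
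with $L=1/\rho_1$. The function $\widehat{g_\rho}$ depends only on $\xi_1$
and $R=|\xi'|$. Fourier inversion in cylindrical coordinates gives
\[
K^\rho_{\sigma\sigma'}\phi=\frac1{(2\pi)^3}\int_\R\int_0^\infty
\widehat{g_\rho}(\xi_1,R)\,e^{i\xi_1x_1}
T_{\xi_1,R}\bigl(e^{-i\xi_1y_1}\phi\bigr)\dd R\dd\xi_1,
\]
where
\[
T_{\xi_1,R}\,\phi=R(i\xi_1-\tau)\,\nu_1\E_R\E_R^*\phi
+iR^2\,\nu\cdot\E_R(\omega\,\E_R^*\phi).
\]
By the dual of \eqref{eq:source} on the strip $\Sigma_{\sigma'}$, the
operator $\E_R^*$ maps into $L^2(S^1,a\dd\omega)$ with norm
$O((\rho/R)^{1/2})$. Composing with \eqref{eq:target} on $\Sigma_\sigma$,
we find
\[
\|T_{\xi_1,R}\|\lesssim(\tau+|\xi|)(\sigma\rho)^{1/2}
\lesssim\tau(1+\rho d_\xi)(\sigma\rho)^{1/2}.
\]
Since $d_\xi^2=\xi_1^2+(R-\tau)^2$, estimate \eqref{eq:grho} with $N=4$
gives
\[
\|K^\rho_{\sigma\sigma'}\|\lesssim
\rho(\sigma\rho)^{1/2}\iint(1+\rho d_\xi)^{-3}\dd R\dd\xi_1
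\lesssim(\sigma/\rho)^{1/2}.\qedhere
\]
\end{proof}

Now sum over $\rho\gtrsim\max(\sigma,\sigma')$ and insert the weights.
The $(\sigma,\sigma')$ block of the last term in \eqref{eq:split} has
weighted norm at most a constant times
\[
\left(\frac{\sigma'}\sigma\right)^{1/8}
\left(\frac\sigma{\max(\sigma,\sigma')}\right)^{1/2}
\le\left(\frac{\min(\sigma,\sigma')}{\max(\sigma,\sigma')}\right)^{1/8}.
\]
These numbers have bounded row and column sums. By Schur's test, the
last term in \eqref{eq:split} is bounded in $\|\cdot\|_*$.

\subsection{The lattice remainder}
Fix a fundamental parallelepiped $\Pi$ for $\Gamma$. For $k$-periodic
$\phi,\psi$ put
\[
\Phi(\xi)=\int_{\Sigma\cap\Pi}e^{-ix\cdot\xi}\phi\dd A,\qquad
\Psi(\xi)=-\int_{\Sigma\cap\Pi}\nu\cdot(i\xi+\tau e)\,
e^{-ix\cdot\xi}\psi\dd A.
\]
Then
\begin{equation}\label{eq:lat}
\langle K^{\mathrm{lat}}\phi,\psi\rangle
=\frac1{|\Pi|}\sum_{\xi\in\Lambda}m(\xi)\Phi(\xi)\overline{\Psi(\xi)}.
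\end{equation}
Cover $\Sigma\cap\Pi$ by finitely many unit balls and use the duals of
\eqref{eq:source} and \eqref{eq:target} with $\rho=1$, so that
$a\asymp1$. Adding the strips by the triangle inequality gives, for
$\xi=(\xi_1,R\omega)$,
\begin{equation}\label{eq:circles}
\begin{aligned}
R^{1/2}\|\Phi(\xi)\|_{L^2(d\omega)}
&\lesssim\sum_\sigma\|\phi\|_{L^2(\Sigma_\sigma)}\lesssim\|\phi\|_*,\\
\frac{R^{1/2}\|\Psi(\xi)\|_{L^2(d\omega)}}{\tau+|\xi|}
&\lesssim\sum_\sigma\sigma^{1/2}\|\psi\|_{L^2(\Sigma_\sigma)}
\lesssim\bigl\||\nu_1|^{1/8}\psi\bigr\|_2.
\end{aligned}
\end{equation}

We pass from circles to lattice points by the usual sampling argument.
The function $\Phi$ is the Fourier transform of a distribution supported
in a fixed ball. Thus $\Phi=\Phi*\eta$ for a fixed Schwartz function
$\eta$, and $|\Phi|^2\lesssim|\Phi|^2*|\eta|$. Since $d_\xi$ is
$1$-Lipschitz,
\begin{equation}\label{eq:sampling}
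\sum_{\xi\in\Lambda}\frac{|\Phi(\xi)|^2}{(1+d_\xi)^N}
\lesssim_N\int_{\R^3}\frac{|\Phi(\xi)|^2}{(1+d_\xi)^N}\dd\xi.
\end{equation}
The same holds for $\Psi$. Use
$d\xi=R\dd\omega\dd R\dd\xi_1$, the bounds \eqref{eq:circles}, and
$\tau+|\xi|\lesssim\tau(1+d_\xi)$. The result is
\[
\sum_\Lambda\frac{|\Phi|^2}{(1+d_\xi)^4}\lesssim\|\phi\|_*^2,\qquad
\sum_\Lambda\frac{|\Psi|^2}{\tau^2(1+d_\xi)^6}
\lesssim\bigl\||\nu_1|^{1/8}\psi\bigr\|_2^2.
\]
Cauchy--Schwarz in \eqref{eq:lat}, with \eqref{eq:m} for $N=5$, shows
that $K^{\mathrm{lat}}$ is bounded in $\|\cdot\|_*$. This completes the
proof of \eqref{eq:K}.

By \eqref{eq:p} and \eqref{eq:sampling}, the square of the left side of
\eqref{eq:volume} is at most a constant times
$\int(1+d_\xi)^{-2}|\Phi|^2\dd\xi$. The region $|\xi|\le2\tau$
contributes $O(\log\tau)\|\phi\|_*^2$, by \eqref{eq:circles}. Elsewhere
$d_\xi\asymp|\xi|$, so the contribution is controlled by
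\[
\|\mathbf1_\Pi\phi\dd A\|_{H^{-1}(\R^3)}^2\lesssim\|\phi\|_{L^2(\Sigma)}^2,
\]
by the trace theorem. This proves \eqref{eq:volume}, and with it
Theorem~\ref{thm:K}.

\section{Complex quasimomenta and absolute continuity}\label{sec:spectrum}

It remains to deduce Theorem~\ref{thm:main}. We assume $2\delta C_*<1$.
Implicit constants in this section may also depend on the coefficients
and on the energy $\lambda$. The constant $C_*$ does not.

\subsection{The Thomas criterion and two auxiliary facts}
Let $\mathcal L$ be either the acoustic operator, or the operator on
$L^2(\R^3;\C^3)$ given by the form
\[
\int\eps^{-1}|\curl H|^2+|\dv H|^2,\qquad H\in H^1.
\]
The Helmholtz decomposition reduces the latter, and its part on
divergence free fields is $M$. Both forms are periodic and coercive on
$H^1$, after adding a multiple of the $L^2$ norm. Their Floquet fibers
therefore make up an entire family of type (B) with compact resolvents.

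We use the following standard consequences \cite{Th,BS,FS}. The
operator $\mathcal L$ has no singular continuous spectrum. If $\lambda$
is an eigenvalue, then for every $\zeta\in\C^3$ the equation
$\mathcal Lu=\lambda u$ has a nonzero weak solution
$u\in H^1_{\mathrm{loc}}$ with $u(x+l)=e^{i\zeta\cdot l}u(x)$ for all
$l\in\Gamma$. We take $\zeta=k+i\tau e$. Then
$\widetilde u=e^{\tau x_1}u$ is $k$-periodic, and
$e^{\tau x_1}\nabla u=\nabla_\tau\widetilde u$. Our goal is to show that
$u=0$ when $\tau$ is large.

The first auxiliary fact is immediate from \eqref{eq:p}:
\begin{equation}\label{eq:G}
\|G_\tau F\|_{H^s}\lesssim\tau^{s-1}\|F\|_2\qquad(0\le s\le2).
\end{equation}
Functions in $H^{5/6}$ have traces in
$H^{1/3}(\Sigma)\subset L^3(\Sigma)$. So \eqref{eq:L3} and \eqref{eq:G}
give
\begin{equation}\label{eq:Gtrace}
\|G_\tau F\|_*\lesssim\tau^{-1/6}\|F\|_2,\qquad
\|\nabla_\tau G_\tau F\|_*\lesssim\tau^{5/6}\|F\|_2.
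\end{equation}
The second is algebraic. For complex numbers $X_\pm$,
\begin{equation}\label{eq:jump}
\eps_+X_+=\eps_-X_-\quad\Longrightarrow\quad
|X_+-X_-|\le2\delta\left|\frac{X_++X_-}2\right|.
\end{equation}

\subsection{The Maxwell operator}
Suppose that
\[
\curl\eps^{-1}\curl H-\nabla\dv H=\lambda H
\]
and that $\widetilde H$ is $k$-periodic. The function $h=\dv H$ solves
$-\Delta h=\lambda h$, so $\widetilde h=\lambda G_\tau\widetilde h$. By
\eqref{eq:G}, $h=0$ for large $\tau$. The field $E=\eps^{-1}\curl H$ then
satisfies
\[
\curl E=\lambda H,\qquad\curl\curl E=\lambda\eps E,\qquad\dv(\eps E)=0.
\]

Since $E$ and $\curl E$ are locally square integrable, we can write
locally $E=Y+\nabla\varphi$ with $Y,\varphi\in H^1$. Then
$\dv(\eps\nabla\varphi)=-\dv(\eps Y)$. Regularity for transmission
problems \cite[Theorem~4.20]{Mc} shows that $\varphi$ is $H^2$ on each
side of $\Sigma$. Hence $E$ is $H^1$ on each side. The surface charge
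\[
\phi=\nu\cdot(\widetilde E_+-\widetilde E_-)
\]
lies in $H^{1/2}(\Sigma)$, and in particular $\|\phi\|_*<\infty$.

Because $\eps$ is locally constant off $\Sigma$, we have
$\nabla_\tau\cdot\widetilde E=\phi\dd A$. The identity
$-\Delta=\curl\curl-\nabla\dv$ now gives
\begin{equation}\label{eq:E}
\widetilde E=\lambda G_\tau(\eps\widetilde E)-\nabla_\tau G_\tau(\phi\dd A).
\end{equation}
For large $\tau$, the first term on the right can be absorbed in $L^2$
by \eqref{eq:G}. Estimate \eqref{eq:volume} then yields
\begin{equation}\label{eq:EL2}
\|\widetilde E\|_2\lesssim(\log\tau)^{1/2}\|\phi\|_*.
\end{equation}

Next take the mean of the normal traces in \eqref{eq:E}:
\[
\tfrac12\,\nu\cdot(\widetilde E_++\widetilde E_-)
=\lambda\,\nu\cdot G_\tau(\eps\widetilde E)-K_\tau\phi.
\]
The normal component of $\eps\widetilde E$ is continuous across $\Sigma$,
so \eqref{eq:jump} applies pointwise. Together with \eqref{eq:K},
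\eqref{eq:Gtrace} and \eqref{eq:EL2}, it gives
\begin{equation}\label{eq:final}
\|\phi\|_*\le
\Bigl(2\delta C_*+O\bigl(\tau^{-1/6}(\log\tau)^{1/2}\bigr)\Bigr)\|\phi\|_*.
\end{equation}
Thus $\phi=0$ for large $\tau$, and $E=0$ by \eqref{eq:EL2}. Now
$\curl H=0$ and $\dv H=0$, so $P_\tau\widetilde H=0$ and $H=0$. This
proves part (1) of Theorem~\ref{thm:main}.

\subsection{The acoustic operator}
Suppose that $-\dv\eps\nabla u+Vu=\lambda wu$ and that $\widetilde u$ is
$k$-periodic. The same regularity theorem shows that $u$ is $H^2$ on
each side of $\Sigma$. Put
\[
W=\frac{\lambda w-V}\eps,\qquad
\phi=\nu\cdot(\nabla_\tau\widetilde u_--\nabla_\tau\widetilde u_+).
\]
Then $P_\tau\widetilde u=W\widetilde u+\phi\dd A$, that is,
\[
\widetilde u=G_\tau(W\widetilde u)+G_\tau(\phi\dd A).
\]
For large $\tau$, \eqref{eq:G} and \eqref{eq:volume} give
$\|\widetilde u\|_2\lesssim\tau^{-1}(\log\tau)^{1/2}\|\phi\|_*$. The mean
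of the two traces of $\nu\cdot\nabla_\tau\widetilde u$ equals
$K_\tau\phi+\nu\cdot\nabla_\tau G_\tau(W\widetilde u)$. Applying
\eqref{eq:jump}, \eqref{eq:K} and the second bound in
\eqref{eq:Gtrace}, we arrive at \eqref{eq:final} again. Hence $\phi=0$
and $u=0$ for large $\tau$, which proves part (2).

\section*{Use of artificial intelligence}
This paper was written by an AI system. It has not been checked by a
human referee.

\end{document}
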